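# Bramson's theorem for the non-local Fisher–KPP equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of $u_t=\Delta u+u(1-\phi*u)$ with localized data converge to the minimal traveling wave, with a convergent shift. This holds in every dimension, for an open set of kernels. The set contains all kernels with small second moment, as well as explicit kernels far from the local case, some with oscillating waves. The comparison principle is replaced by a Liouville theorem, proved with a weighted relative entropy. We also show that the Bramson shift exists for every kernel with finite second moment, and that convergence to a wave can fail in this generality. For positive definite kernels with heavy tails we find the exact constant in the delay.

## 1. Introduction

We consider
$$u_t=\Delta u+u(1-\phi*u),\qquad \phi*u(x)=\int_{\mathbb R^d} u(x-y)\,\phi(dy),\tag{1}$$
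and put
$$\nu=\frac{d+2}{2},\qquad m(t)=2t-\nu\log t .$$
For the local equation $\phi=\delta_0$ with $d=1$, Bramson [5] proved that steep data converge to the minimal wave located at $m(t)+s_\infty$. For $d\ge2$ the position is due to Gärtner [9], and the convergence of the shift to Roquejoffre, Rossi and Roussier-Michon [17]. These proofs use the comparison principle, which (1) does not have.

### Previous results

For non-local kernels, the following was known in dimension one.

- Waves of speed $2$ exist [2, 13]. Fang and Zhao [8] determined when a monotone wave exists and proved uniqueness among monotone waves. See [13] for further uniqueness and non-uniqueness results.
- Solutions are bounded and spread at speed $2$ (Hamel and Ryzhik [12]).
- The sharpest results on the Cauchy problem are due to Penington [16] and to Bouin, Henderson and Ryzhik [4]. For $\phi(y)\asymp|y|^{-r}$, the latter place the front at $2t-\frac32\log t+O(1)$ when $r>3$. For $r=3$ and $1<r<3$ they show that the delay has order $\log t$ and $t^{(3-r)/(1+r)}$ respectively, with non-matching constants.
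- Bouin and Henderson [3] found the sharp constants for a related *local* equation, implicitly when $r<3$.

Without a comparison principle, Avery and Scheel [1] proved front selection for local equations, under spectral hypotheses and for an open class of data near the front. To my knowledge, convergence to a wave from general localized data was not known for (1) with any $\phi\neq\delta_0$.

### Results

Let $B$ be the open ball of radius $\log(5/2)$ about the origin. A *kernel* is a probability measure $\phi$ with $\phi(B)>0$. This includes all kernels of [4, 12, 16]. Let $\mathcal K$ be the set of kernels with finite second moment, with the Wasserstein-2 topology (weak convergence together with convergence of second moments).

A datum $0\le u_0\in L^\infty$ is *admissible* in either of two cases:

- it is nonzero and compactly supported;
- $d=1$ and it is *front-like*, meaning $u_0(x)=0$ for large $x$ and $\liminf_{x\to-\infty}u_0>0$.

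For front-like data the only direction considered is $\mathbf e=+1$, and $|x|$ in Theorems 1 and 2 is to be read as $x$.

A *minimal wave* in the unit direction $\mathbf e$ is a bounded positive solution $U(x\cdot\mathbf e-2t)$ with $U(+\infty)=0$ and $\liminf_{-\infty}U>0$. Consider two conditions on a kernel.

**(A)** $\phi$ is even, $\int e^{a|y|}\phi(dy)<\infty$ for some $a>1/2$, and $\cosh(\mathbf e\cdot y/2)\,\phi(dy)$ has a nonnegative Fourier transform for every unit vector $\mathbf e$.

**(B)** $\beta:=\int e^{-|y|}\phi(dy)>2/5$, and $\int|y|^2e^{a|y|}\phi(dy)<4\beta$ for some $a>\beta^{-1/2}$.

**Theorem 1 (convergence to the wave).** *There is an open set $\mathcal O\subset\mathcal K$, containing every kernel that satisfies (A) or (B), such that the following holds for $\phi\in\mathcal O$.*

1. *In each direction there is a minimal wave $U_{\mathbf e}$, unique up to translation. It satisfies $U_{\mathbf e}(-\infty)=1$ and can be normalized by $U_{\mathbf e}(\xi)\sim\xi e^{-\xi}$ as $\xi\to+\infty$.*
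2. *For every admissible $u_0$ there is a continuous function $s_\infty$ of the direction such that, with $\mathbf e=x/|x|$,*
$$\lim_{t\to\infty}\ \sup_x\big|u(t,x)-U_{\mathbf e}\big(|x|-m(t)-s_\infty(\mathbf e)\big)\big|=0 .$$

**Examples.**

- The measure $\delta_0$ satisfies (A). Hence $\mathcal O$ contains *every* kernel with $\int|y|^2\phi(dy)\le\varepsilon_0(d)$, including asymmetric kernels and kernels with algebraic tails.
- Every probability measure supported in $\{|y|\le3/4\}$ satisfies (B), with $a=3/2$. For $d=1$, (B) also holds for top-hat kernels of half-width at most $5/4$ and Gaussians of standard deviation at most $2/3$.
- The Green function of $1-\sigma^2\Delta$ satisfies (A) for $\sigma<2$, because $(1-\sigma^2/4+\sigma^2|k|^2-i\sigma^2k\cdot\mathbf e)^{-1}$ has positive real part. For $d=1$ it is $e^{-|y|/\sigma}/2\sigma$. When $1<\sigma<2$, the characteristic equation $(\lambda^2+2\lambda)(1-\sigma^2\lambda^2)=1$ at $U=1$ has no positive or imaginary root. The limiting wave then oscillates around $1$.

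The shift itself needs no structural assumption.

**Theorem 2 (the Bramson shift).** *Let $\phi\in\mathcal K$ and let $u_0$ be admissible. There are $c,C>0$ such that, for large $t$,*
$$u(t,x)\ge c\ \text{ if }|x|\le m(t),\qquad u(t,x)\le C(1+\xi)e^{-\xi}\ \text{ if }\xi=|x|-m(t)\ge0 .\tag{2}$$
*There is a continuous function $s_\infty$ such that*
$$\lim_{\xi\to\infty}\limsup_{t\to\infty}\ \sup_{\mathbf e}\left|\frac{u\big(t,(m(t)+s_\infty(\mathbf e)+\xi)\mathbf e\big)}{\xi e^{-\xi}}-1\right|=0 .\tag{3}$$
*Conversely, if $d=1$, $\phi$ is an even kernel, and (2) holds for some front-like datum, then $\phi$ has finite second moment.*

Theorem 1 does not extend to all of $\mathcal K$, even locally near the front.

**Theorem 3 (failure of convergence).** *For $d=1$ there are a smooth positive kernel with Gaussian tails, a nonconstant periodic steady state $P$, and a front-like datum such that*
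$$|u(t,x)-P(x)|\le Ce^{-c(m(t)-x)}\qquad\text{for all } x\text{ and all large }t.$$
*No locally uniform limit of $u(t_n+t,m(t_n)+x)$, with $t_n\to\infty$, is a traveling wave.*

Finally, we close the gap between the constants in [4] for positive definite kernels of any width. In the notation of [4], $q=r-1$.

**Theorem 4 (heavy tails).** *Let $d=1$ and let $u_0$ be front-like. Let $\phi$ be an even kernel with $\hat\phi\ge0$ and with density $\phi(y)\sim Aq|y|^{-1-q}$ at infinity, where $A>0$ and $0<q\le2$. Put $J=\sqrt\pi\,\Gamma(\frac12+\frac1q)/\Gamma(\frac1q)$ and*
$$D_A(t)=\begin{cases}\dfrac{2+q}{2-q}\,(AJ^q)^{\frac2{2+q}}\;t^{\frac{2-q}{2+q}},&q<2,\\[2mm]\big(1+\sqrt{A+1/4}\,\big)\log t,&q=2.\end{cases}$$
*For every $\varepsilon>0$, as $t\to\infty$, we have $u\to1$ uniformly on $x\le2t-(1+\varepsilon)D_A(t)$ and $u\to0$ uniformly on $x\ge2t-(1-\varepsilon)D_A(t)$.*

For example, the Cauchy kernel $\sigma/(\pi(\sigma^2+y^2))$ has delay $3(\sigma/2)^{2/3}t^{1/3}$.

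Conditions (A) and (B) are only sufficient. The kernel of Theorem 3 is not even, and I do not know whether convergence near the front can fail for an even kernel. Convergence in shape for heavy tails is not addressed here.

### Method

The use of a Dirichlet problem and its first moment comes from [11, 15]. The passage from a Liouville theorem to convergence follows [11]. The Harnack inequality (4) is from [4], and Feynman–Kac estimates for (1) appear in [16].

Relative entropy is the classical Lyapunov function of Lotka–Volterra systems, and has been used for steady states, for instance in [10, 14]. The main new step is to apply it to two *fronts*, with the critical weight $e^{x\cdot\mathbf e}$ and a suitable adjoint solution (Section 5).

## 2. Two a priori estimates

Let $G_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$. Solutions are nonnegative, and *entire* means defined for all $t\in\mathbb R$. By parabolic estimates, uniformly bounded solutions with weakly convergent kernels converge locally, along subsequences, to solutions. We use this without comment.

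**Lemma 5.** *Let $\phi$ be a finite positive measure and $0\le\phi'\le\phi$. Put $\beta'=\int e^{-|y|}\phi'(dy)$, and suppose that $\kappa:=\beta'-\frac25\phi'(\mathbb R^d)>0$. Then bounded entire solutions of (1) satisfy $u\le1/\beta'$. Solutions of the Cauchy problem satisfy $u\le\kappa^{-1}\max(4,16\beta'\|u_0\|_\infty)$.*

For a kernel we may always take $\phi'=\phi|_B$. Under (B) we may take $\phi'=\phi$.

*Proof.* Let $S=\sup u$, $\theta=u/S$ and $0<\varepsilon\le\kappa/(16\beta')$. For the Cauchy problem, take the supremum over an arbitrary interval $[0,T]$, set $\theta=0$ for $t<0$, take $\varepsilon=\kappa/(16\beta')$, and assume $\|u_0\|_\infty\le\varepsilon S$, since otherwise we are done.

Choose $(t,x)$ with $\theta(t,x)\ge1-\varepsilon$. Let $\mathbb E$ denote the average over the points $(t-s,x-z)$ with respect to the probability measure $4e^{-4s}G_s(z)\,ds\,dz$. Put $h=\mathbb E[1-\theta]$ and $\lambda=1-5h$. Duhamel's formula for $\partial_t-\Delta+4$ gives
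$$S\,\mathbb E[\theta\,\phi'*\theta]\le\lambda+8\varepsilon .$$

Under this measure each coordinate of $z$ has density $e^{-2|z_1|}$. The total variation distance between the measure and its translate by $y$ is therefore $\mathbb P(|z_1|<|y|/2)=1-e^{-|y|}$. Since $\theta_1\theta_2\ge\theta_1+\theta_2-1$ on $[0,1]^2$, we get $\mathbb E[\theta\,\theta(\cdot-y)]\ge e^{-|y|}-2h$. Hence
$$S\big(\kappa+(\beta'-\kappa)\lambda\big)\le\lambda+8\varepsilon,\qquad-8\varepsilon\le\lambda\le1 .$$
The bracket is at least $\kappa/2$, so $S\le4/\kappa$. For an entire solution, let $\varepsilon\to0$ with $\lambda\to\lambda_0\in[0,1]$. The limiting bracket is positive and at least $\beta'\lambda_0$, so $S\le1/\beta'$. ∎

Suppose now that $u\le M$ and $\phi*u\le M$ on $[t-1,t]$. Then
$$e^{-M}G_1*u(t-1)\le u(t)\le e\,G_1*u(t-1).$$
Since $\int G_1(z+y)^2/G_1(z)\,dz=e^{|y|^2/2}$, the Cauchy–Schwarz inequality gives
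$$u(t,x+y)\le C_Me^{|y|^2/4}\sqrt{u(t,x)} .\tag{4}$$
So for each $\varepsilon>0$ there is $\delta(\varepsilon)>0$, uniform over tight families of kernels, such that
$$u(t,x)\le\delta(\varepsilon)\ \Longrightarrow\ \phi*u(t,x)\le\varepsilon .\tag{5}$$
In particular $u_t\ge\Delta u+u/2$ wherever $u\le\delta_0:=\delta(1/2)$. This gives two minimum principles.

- **(M1)** If $u\ge c$ on the parabolic boundary of a region in $\{t\ge1\}$, then $u\ge\min(c,\delta_0)$ in that region.
- **(M2)** A bounded entire solution with positive infimum satisfies $u\ge\delta_0$. If it has positive infimum on a uniformly moving half-space and $u\ge c$ on its boundary, then $u\ge\min(c,\delta_0)$ there.

For (M2), compare with $\min(e^{(t-t_0)/2}\inf u,\,c,\,\delta_0)$ and let $t_0\to-\infty$.

## 3. Proof of Theorem 2

Fix $\mathbf e$ and write $x=(x_1,x')$ with $x_1=x\cdot\mathbf e$. All estimates below are uniform in $\mathbf e$. Let $M=\sup u$ and
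$$v(t,x)=e^{x_1}u(t,x+2t\mathbf e),\qquad V(t,x)=(\phi*u)(t,x+2t\mathbf e),\qquad\bar v(t,x_1)=\int v\,dx' .$$
Then
$$v_t=\Delta v-Vv,\qquad v\le Me^{x_1},\qquad v(t)\le G_t*v_0 .$$

The Dirichlet heat kernel of $\{x_1>b\}$ is
$$p_s(x,y)=G_s(x-y)\big(1-e^{-\xi\eta/s}\big)\le Cs^{-\nu}\xi\eta,\qquad\xi=x_1-b,\quad\eta=y_1-b .$$
For $0\le T<t$ and $\xi>0$, Duhamel's formula reads
$$v(t,x)=\int_{\eta>0}p_{t-T}(x,y)v(T,y)\,dy-\int_T^t\!\!\int_{\eta>0}p_{t-s}(x,y)(Vv)(s,y)\,dy\,ds+\mathcal B,\tag{6}$$
where the boundary term satisfies $0\le\mathcal B\le Me^b$. For a given final time $t\ge2$ we take $b=b(t)=-\nu\log t$. If $T\le t/2$, it follows that for all $x$
$$v(t,x)\le Ct^{-\nu}\Big(1+\xi_+\int(y_1-b)_+v(T,y)\,dy\Big).\tag{7}$$

**Step 1: the upper bound.** This step uses no moment of $\phi$. For $K$ large, the part of $G_t*v_0$ in $|x'|>K\sqrt{t\log t}$ has integral $O(t^{-2})$, both in $x'$ and in $x$. On the complement use (7) with $T=0$. This gives
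$$\bar v(t,x_1)\le Ct^{-7/5}(1+(x_1)_+).\tag{8}$$
The moment $\alpha(t)=\int(x_1)_+v\,dx$ satisfies
$$\alpha'(t)=\bar v(t,0)-\int(x_1)_+Vv\,dx .$$
Since $\alpha\ge0$ and $\bar v(\cdot,0)$ is integrable, $\alpha$ is bounded and has a limit $\alpha_\infty(\mathbf e)$. Moreover
$$\int_0^\infty\!\!\int(x_1)_+Vv\,dx\,dt<\infty.\tag{9}$$

To bound the mass, use (8) for $|x_1|\le t^{2/5}$, and the bound on $\alpha$ for $x_1>t^{2/5}$. For $x_1<-t^{2/5}$, use $v\le Me^{x_1}$ with the same transverse cutoff. We obtain
$$\int v(t,x)\,dx\le Ct^{-2/5}.\tag{10}$$
Now (7) with $T=t/2$ gives
$$v(t,x)\le Ct^{-\nu}\big(1+(x_1-b(t))_+\big),\tag{11}$$
which is the upper bound in (2).

**Step 2: the limit is positive and continuous.** Define the nonincreasing function
$$W(\xi)=C\big(e^{-\xi_+/4}+\phi(\{|y|>\xi_+/2\})\big).\tag{12}$$
By (11), $V(t,x)\le W(x_1-b(t))$ for $t\ge2$. As $v$ is bounded, $V\le W(x_1)$ for all $t\ge0$. The second moment of $\phi$ gives $\int_0^\infty(1+\xi)W\,d\xi<\infty$.

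Let $\Psi''=W\Psi$ on $(0,\infty)$, with $\Psi(0)=0$ and $\Psi'(0)=1$, and extend $\Psi$ by zero. Then $\xi_+\le\Psi(\xi)\le C\xi_+$, and $\int\Psi(x_1)v\,dx$ is nondecreasing in time. Hence $\alpha_\infty\ge c>0$.

Testing the equation with $\min((x_1)_+,z)$ gives $\int_0^\infty\bar v(s,z)\,ds\le C$ for all $z\ge0$. Together with (8), this yields
$$\int_T^\infty\!\!\int(x_1)_+Vv\le C\int_0^\infty zW(z)\min\big(1,(1+z)T^{-2/5}\big)dz\ \xrightarrow[T\to\infty]{}\ 0 .\tag{13}$$
So $\alpha(t)\to\alpha_\infty$ uniformly in $\mathbf e$, and $\alpha_\infty$ is continuous.

**Step 3: the asymptotics.** Take $T=\sqrt t$ in (6), with $\xi>0$ and $x'$ in bounded sets.

In the first integral, the region $|y|>t^{1/3}$ contributes $o(t^{-\nu})$, because $v(T)\le G_T*v_0$. On the rest, $p_{t-T}=(1+o(1))(4\pi)^{-d/2}t^{-\nu}\xi\eta$. By (10), the first integral therefore equals
$$t^{-\nu}\big(e^{s_\infty}\xi+o(1)\big),\qquad e^{s_\infty(\mathbf e)}:=(4\pi)^{-d/2}\alpha_\infty(\mathbf e).$$

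In the second integral, the times $s\le t/2$ contribute at most
$$Ct^{-\nu}\xi\int_T^\infty\!\!\int\big((y_1)_++|b|\big)Vv=o(t^{-\nu}).$$
Here we used (13), (10) and $\int_T^\infty\!\int Vv\le\int v(T)$.

For $s\ge t/2$ we have $Vv\le Ct^{-\nu}(1+\eta)W(\eta-\nu)$. Also $\int_0^\infty\!\int p_s\,dy'ds=\min(\xi,\eta)$. Thus these times, together with $\mathcal B$, contribute at most $t^{-\nu}\omega(\xi)$, where
$$\omega(\xi)=C+C\int_0^\infty\min(\xi,\eta)(1+\eta)W(\eta-\nu)\,d\eta=o(\xi)\quad(\xi\to\infty).\tag{14}$$

We have proved that, locally uniformly in $\xi>0$ and $x'$,
$$\limsup_{t\to\infty}\big|e^\xi u\big(t,(m(t)+\xi)\mathbf e+x'\big)-e^{s_\infty(\mathbf e)}\xi\big|\le\omega(\xi).\tag{15}$$
This gives (3). For each large $R$ it also bounds $u$ from below on $|x|=m(t)+R$ at large times. By (M1), $u$ is then bounded below on $|x|\le m(t)+R$. This completes (2).

**Step 4: the converse.** Assume (2) with $d=1$. Apply (6) at $x=b(t)$, with boundary $b(t)-L$ and $T=t/2$. By (10) we get $c\le Me^{-L}+CL\alpha_\infty$ for every $L>0$, so $\alpha_\infty>0$.

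Next, $\frac d{dt}\int x_+^3v\le6\alpha(t)\le C$. So for some $R$ and all large $t$ we have $\int_0^{R\sqrt t}xv\ge\alpha_\infty/2$. On that interval, (2) gives $V\ge c\,\phi([2R\sqrt t,\infty))$. By (9), the function $t\mapsto\phi([2R\sqrt t,\infty))$ is integrable. For even $\phi$ this says that the second moment is finite. ∎

## 4. Critical fronts

In the frame moving with velocity $2\mathbf e$, the equation is
$$\mathcal Lu=u(1-\phi*u),\qquad\mathcal L=\partial_t-\Delta-2\partial_{x_1}.\tag{16}$$
A *critical front* is a bounded positive entire solution of (16) such that
$$\inf_{x_1\le0}u>0,\qquad\frac{u(t,x)}{x_1e^{-x_1}}\to1\ \text{ as }x_1\to\infty,\text{ uniformly in }(t,x').$$

Let $\phi\in\mathcal K$, $t_n\to\infty$ and $\mathbf e_n\to\mathbf e$. By (15) and the lower bound following it, every limit of
$$u\big(t_n+t,\ (m(t_n)+s_\infty(\mathbf e_n)+2t)\mathbf e_n+x\big)\tag{17}$$
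is a critical front in direction $\mathbf e$. In particular, critical fronts exist.

We use the following comparison. Let $z$ be defined for $t\in\mathbb R$ and $x_1\ge0$. Suppose it is bounded on slabs $0\le x_1\le R$ and is $o(x_1)$ uniformly. If $z\le z_0$ at $x_1=0$ and $z_t-\Delta z\le g(x_1)$ with $g\ge0$, then
$$z\le z_0+\int_0^\infty\min(x_1,\eta)g(\eta)\,d\eta .\tag{18}$$
To see this, add $\varepsilon x_1$ to the right side and apply the maximum principle for bounded entire subsolutions in a wide slab.

**Lemma 6.** *Let $\phi_n\to\phi$ in $\mathcal K$. There are $C$ and a function $\omega(\xi)=o(\xi)$ such that, for large $n$, every critical front of $\phi_n$ in every direction satisfies*
$$|e^{x_1}u-x_1|\le\omega(x_1)\quad(x_1\ge0),\qquad C^{-1}\le\frac{u}{(1+(x_1)_+)e^{-(x_1)_+}}\le C .\tag{19}$$

*Proof.* Since $\liminf\phi_n(B)>0$, Lemma 5 gives a uniform bound $M$. Apply (18) to $z=e^{x_1}u-x_1$ with $g=0$. This gives $e^{x_1}u\le M+x_1$ for $x_1\ge0$. Hence $\phi_n*u\le W_n(x_1)$, where $W_n$ is defined from $\phi_n$ by (12).

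Now apply (18) to $-z$ with $g=(M+\eta)W_n$. This gives the first estimate, with $\omega$ the supremum over $n$ of the functions (14). It is $o(\xi)$ because $|y|^2$ is uniformly integrable for the $\phi_n$.

The lower bound follows for $x_1\ge R$, with $R$ uniform. By (4), $u$ has positive infimum on $x_1\le R$, and (M2) makes that bound uniform too. ∎

## 5. The entropy argument

Let $U$ be a critical front or the constant $1$. A *perturbation* of $U$ is a pair $(w,f)$ of functions on $\mathbb R\times\mathbb R^d$, with $w$ bounded, of one of two types:

- *nonlinear:* $f=U(e^w-1)$, and $U+f$ solves (16);
- *linear:* $f=Uw$, and $\mathcal Lf=(1-\phi*U)f-U\,\phi*f$.

When $U$ is a front, we also require $w\to0$ uniformly as $x_1\to+\infty$. We call $U$ *rigid* if it has no nonzero perturbation.

If $1$ is rigid, it is the only bounded entire solution with positive infimum. By (19), a rigid front is the only critical front in its direction. It is then invariant under translations of $t$ and $x'$, so it is a minimal wave.

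**Proposition 7.** *Under (A), the constant $1$ and all critical fronts are rigid. Under (B), the constant $1$ and all critical fronts depending only on $x_1$ are rigid.*

Set $H=U(e^w-1-w)$ in the nonlinear case and $H=Uw^2/2$ in the linear case. In both cases $H\asymp Uw^2$, $|f|\asymp U|w|$, and
$$\mathcal LH=(1-\phi*U)H-U|\nabla w|^2-f\,\phi*f .\tag{20}$$
Indeed, in the nonlinear case, with $u=U+f$, the chain rule gives
$$\mathcal LH=(1-U/u)\,\mathcal Lu-w\,\mathcal LU-U|\nabla w|^2 .$$
In the linear case it gives $\mathcal LH=w\mathcal Lf-\frac12w^2\mathcal LU-U|\nabla w|^2$. Both reduce to (20). By (19) and parabolic estimates, $\nabla\log U$ and $\nabla w$ are bounded, which justifies the integrations below.

Call a weight $\chi>0$ *$\varepsilon$-flat* if $|\nabla\log\chi|\le\varepsilon$.

**Lemma 8.** *Let $\mu$ be a finite positive measure with an exponential moment. Suppose that $\lambda\ge0$ and $\frac\lambda2|k|^2+\operatorname{Re}\hat\mu(k)\ge c$ for all $k$. Then, for $\varepsilon$-flat $\chi$,*
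$$\int\chi\big(\lambda|\nabla F|^2+F\,\mu*F\big)\ge(c-o(1))\int\chi F^2\qquad(\varepsilon\to0).$$

*Proof.* Put $\tilde F=\sqrt\chi F$. Then $|\nabla\tilde F|^2\le2\chi|\nabla F|^2+\varepsilon^2\tilde F^2$, and
$$\Big|\int\chi F\,\mu*F-\int\tilde F\,\mu*\tilde F\Big|\le\int(e^{\varepsilon|y|/2}-1)\mu(dy)\int\tilde F^2 .$$
Apply Plancherel's theorem to $\tilde F$. ∎

*Proof of Proposition 7.*

**Step 1: the non-local term.** Let $U$ be a front as in the statement. We claim that for $\varepsilon$-flat $\chi$,
$$\int\chi e^{x_1}\big(U|\nabla w|^2+f\,\phi*f\big)\ge-o(1)\int\chi e^{x_1}f^2\qquad(\varepsilon\to0).\tag{21}$$
Under (A), this is Lemma 8 with $F=e^{x_1/2}f$, $\mu=e^{y_1/2}\phi$ and $\lambda=c=0$.

Under (B), let $M=1/\beta\ge1$, which bounds all bounded entire solutions. Where $w>0$ we have $f\le Mw$, and where $w<0$ we have $|f|\le U|w|$. The product $f(x)f(x-y)$ is negative only when $w(x)$ and $w(x-y)$ have opposite signs. Therefore
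$$\begin{aligned}-f(x)f(x-y)&\le\frac M4\max\big(U(x),U(x-y)\big)\big(w(x)-w(x-y)\big)^2\\&\le\frac M4\max\big(U(x),U(x-y)\big)\,|y|^2\!\int_0^1|\nabla w(x-\theta y)|^2d\theta .\end{aligned}\tag{22}$$

The function $v=e^{x_1}U$ satisfies $0\le v''\le Mv$ and vanishes at $-\infty$. Hence $0\le v'\le\sqrt M\,v$. For $z=x-\theta y$ it follows that
$$e^{x_1}\max\big(U(x),U(x-y)\big)=\max\big(v(x),e^{y_1}v(x-y)\big)\le e^{\sqrt M|y|}v(z).$$
Also $\chi(x)\le e^{\varepsilon|y|}\chi(z)$. So for $\varepsilon\le a-\sqrt M$,
$$-\int\chi e^{x_1}f\,\phi*f\le\vartheta\int\chi e^{x_1}U|\nabla w|^2,\qquad\vartheta:=\frac1{4\beta}\int|y|^2e^{a|y|}\phi(dy)<1 .$$
This proves (21).

**Step 2: an adjoint weight.** Let $\varrho$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $0<\varepsilon<1$, let $\psi''=\varepsilon^2\varrho\psi$ with $\psi(z)=e^{\varepsilon z}$ for $z\le-1$. Then $p=\psi'/\psi$ lies in $(0,\varepsilon]$, and $\psi$ is affine and increasing on $[0,\infty)$. Solve
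$$\partial_s\chi_1=\chi_1''-\varepsilon^2\varrho\chi_1,\qquad\chi_1(0,z)=\frac{\psi(z)}{1+e^{\varepsilon z}} .$$
Then $\int\psi\chi_1\,dz$ is finite and constant in $s$, and $\chi_1\le Cs^{-1/2}$.

The functions $Z_1=\chi_1'+\varepsilon\chi_1$ and $Z_2=p\chi_1-\chi_1'$ are initially nonnegative, and satisfy
$$\partial_sZ_1=Z_1''-\varepsilon^2\varrho Z_1-\varepsilon^2\varrho'\chi_1,\qquad\partial_sZ_2=Z_2''-(\varepsilon^2\varrho-2p')Z_2 .$$
They remain nonnegative, so $\chi_1(s)$ is $\varepsilon$-flat.

Let $\chi_2(s,x')$ solve the heat equation in $x'$ with datum $e^{-\varepsilon|x'|}$, and set $\chi_2=1$ if $d=1$. It is $\varepsilon$-flat and has constant mass. Thus $\chi=\chi_1\chi_2$ is $2\varepsilon$-flat.

**Step 3: rigidity of fronts.** Put $h=e^{x_1}H$. By (20),
$$h_t=\Delta h-(\phi*U)h-e^{x_1}\big(U|\nabla w|^2+f\,\phi*f\big).$$
Fix $t_0$, and for $t\le t_0$ let $E(t)=\int\chi(t_0-t,x)h(t,x)\,dx$. By (21),
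$$E'\le\int\chi(\varepsilon^2\varrho-\phi*U)h+o(1)\int\chi e^{x_1}f^2 .$$
By (19) and $\phi(B)>0$, we have $\phi*U\ge cU$. Hence $\varrho\le C\,\phi*U$ and $e^{x_1}f^2\le C(\phi*U)h$, with $C$ independent of $\varepsilon$. Fix $\varepsilon$ so small that $E'\le0$.

Now $h\le Ce^{x_1}$ for $x_1\le0$, and $h\le C(1+x_1)w^2$ for $x_1\ge0$. So $h/\psi(x_1)\to0$ uniformly as $|x_1|\to\infty$. For each $\eta>0$ this gives
$$E(t)\le\eta\int\psi\chi\,dx+C_\eta(t_0-t)^{-1/2}.$$
The integral on the right is constant in $t$, so $E(-\infty)=0$. Therefore $E(t_0)=0$ and $w(t_0)\equiv0$.

**Step 4: rigidity of $1$.** Work in the original frame, where (20) reads $H_t=\Delta H-|\nabla w|^2-f\,\phi*f$. Here $H\asymp f^2$ and $|\nabla w|^2\ge\lambda|\nabla f|^2$ for some $\lambda>0$. Take $\chi=\exp(-\varepsilon\sqrt{1+|x|^2})$. We claim that, with $c>0$ independent of small $\varepsilon$,
$$\int\chi\big(|\nabla w|^2+f\,\phi*f\big)\ge c\int\chi f^2 .\tag{23}$$

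Under (A) we have $\hat\phi\ge0$, because $1/\cosh(y_1/2)$ is positive definite. So (23) follows from Lemma 8.

Under (B), (22) gives $-\int\chi f\,\phi*f\le\vartheta\int\chi|\nabla w|^2$. For $0<\tau<1$, the left side of (23) is therefore at least
$$\int\chi\big((1-\vartheta)\lambda|\nabla f|^2+\tau f\,\phi*f\big).$$
Since $\operatorname{Re}\hat\phi(k)\ge1-C|k|^2$, Lemma 8 gives (23) for small $\tau$.

As $\Delta\chi\le C\varepsilon\chi$, the function $E=\int\chi H$ satisfies $E'\le-cE$ on $\mathbb R$. It is bounded and nonnegative, so it vanishes. ∎

## 6. Proof of Theorem 1

Let $\mathcal R$ be the set of pairs $(\phi,\mathbf e)$, with $\phi\in\mathcal K$, for which $1$ is rigid and there is a rigid critical front in direction $\mathbf e$.

**Step 1: $\mathcal R$ is open.** Suppose that $(\phi_n,\mathbf e_n)\notin\mathcal R$ converge to $(\phi,\mathbf e)\in\mathcal R$. Rotating the kernels, we may assume $\mathbf e_n=\mathbf e$. Critical fronts always exist. So there is $U_n$, either a critical front or the constant $1$, with a nonzero perturbation $(w_n,f_n)$.

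Put $u_n=U_n+f_n$ in the nonlinear case and $u_n=U_n$ in the linear case. Then
$$\mathcal Lf_n=(1-\phi_n*U_n)f_n-u_n\,\phi_n*f_n .\tag{24}$$
Let $N_n=\sup|f_n|/U_n$, and choose points $(t_n,x_n)$ where $|f_n|/U_n\ge N_n/2$.

If the $U_n$ are fronts, so are the $u_n$. By Lemma 6, $z=e^{x_1}f_n$ satisfies $|z_t-\Delta z|\le CN_n(1+x_1)W_n(x_1)$ for $x_1\ge0$. Then (18) gives
$$|f_n|/U_n\le CN_n\,\omega(x_1)/(1+x_1)\qquad(x_1\ge0).\tag{25}$$
So $(x_n)_1$ is bounded above. After passing to a subsequence there are two cases.

*The $U_n$ are fronts and $(x_n)_1$ is bounded.* Translate by $(t_n,x_n')$. By Lemma 6, $U_n$ and $u_n$ converge to critical fronts of $\phi$, so both converge to the rigid front $U$. By (24) and (25), $f_n/N_n$ converges to a nonzero linear perturbation of $U$. This is a contradiction.

*Either $(x_n)_1\to-\infty$ or $U_n\equiv1$.* Translate by $(t_n,x_n)$. By Lemmas 5 and 6 and (M2), $U_n$ and $u_n$ converge to bounded entire solutions with positive infimum, hence to $1$. Then $f_n/N_n$ converges to a nonzero linear perturbation of $1$, again a contradiction.

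The sphere is compact, so the set
$$\mathcal O=\{\phi:(\phi,\mathbf e)\in\mathcal R\text{ for all }\mathbf e\}$$
is open. By Proposition 7 it contains all kernels satisfying (A).

**Step 2: kernels satisfying (B).** For $0\le\theta\le1$, let $\phi^\theta$ be the image of $\phi$ under $y\mapsto\theta y$. This is a continuous path in $\mathcal K$, and each $\phi^\theta$ satisfies (B). The set of $\theta$ with $(\phi^\theta,\mathbf e)\in\mathcal R$ contains $0$ and is open in $[0,1]$.

It is also closed. If $\theta_n\to\theta$ with $\theta_n$ in the set, the corresponding waves converge along a subsequence, by Lemma 6, to a critical front of $\phi^\theta$ depending only on $x_1$. Proposition 7 then applies. Hence the set contains $1$, and $\phi\in\mathcal O$.

**Step 3: the waves.** Let $\phi\in\mathcal O$, and let $U_{\mathbf e}$ be the unique critical front in direction $\mathbf e$. It is a minimal wave, and rigidity of $1$ gives $U_{\mathbf e}(-\infty)=1$.

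Let $U$ be any minimal wave and put $v=e^\xi U$. Then $v''=Vv$ with $V=\phi*U$, so $v$ is convex and increasing. The ratio $p=v'/v>0$ solves $p'=V-p^2$, and $V(+\infty)=0$. So $p(+\infty)=0$. Hence $U\le Ce^{-\xi/2}$ and $\int_0^\infty\xi V\,d\xi<\infty$. By Gronwall's inequality, $v'$ has a finite positive limit. A translate of $U$ is thus a critical front, and equals $U_{\mathbf e}$.

**Step 4: convergence.** Take any $t_n\to\infty$ and any $x_n$, with directions $\mathbf e_n\to\mathbf e$. Put $\xi_n=|x_n|-m(t_n)-s_\infty(\mathbf e_n)$. Along a subsequence, $u(t_n,x_n)$ and $U_{\mathbf e_n}(\xi_n)$ have the same limit:

- If $\xi_n\to+\infty$, both tend to $0$, by (2) and (19).
- If $\xi_n\to\xi\in\mathbb R$, both tend to $U_{\mathbf e}(\xi)$, by (17), Lemma 6 and uniqueness of the critical front.
- If $\xi_n\to-\infty$, both tend to $1$, because the translated limits are bounded entire solutions with positive infimum. ∎

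## 7. Proof of Theorem 3

Let $g$ and $j$ be centered Gaussian densities with variances $\sigma^2$ and $1$, where $\sigma$ is large. Put $k=\sigma^{-3/4}$, and let $\ell$ be a positive odd multiple of $\pi/k$. We use
$$K=g+\varepsilon j(\cdot-\ell)$$
in place of $\phi$. Dividing $K$ by $1+\varepsilon$ and multiplying $u$ by $1+\varepsilon$ restores the normalization.

**The pattern.** On even $2\pi/k$-periodic functions, the steady equation does not depend on $\ell$. Its linearization at the constant $1/(1+\varepsilon)$ acts on $\cos nkx$ with eigenvalue
$$-n^2k^2-\frac{\hat g(nk)+(-1)^n\varepsilon\hat j(nk)}{1+\varepsilon}.$$
For $n=1$ this crosses zero transversally at
$$\varepsilon_*=\frac{k^2+\hat g(k)}{\hat j(k)-k^2}\sim k^2=\sigma^{-3/2}.$$
At that value all other eigenvalues are negative. The Crandall–Rabinowitz theorem on bifurcation from a simple eigenvalue [6] gives nonconstant steady states $P$, with $\varepsilon$ arbitrarily close to $\varepsilon_*$ and $P$ arbitrarily $C^2$-close to $1/(1+\varepsilon_*)$. We take $\varepsilon\le2\varepsilon_*$, $\frac12\le P\le1$, and $u_0=P\mathbf 1_{x<0}$.

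**Bounds independent of $P$ and $\ell$.** Lemma 5 with $\phi'=g|_{[-1/2,1/2]}$ gives $u\le M=C\sigma$. Fix $\sigma$ so large that $2\varepsilon_*M\le1/4$. By (4) there is $\delta>0$, depending only on $\sigma$, such that $u\le\delta$ implies $g*u\le1/4$, and hence $K*u\le1/2$.

By Theorem 2, limits of $u$ along sequences with $t_n\to\infty$ and $x_n-m(t_n)\to-\infty$ have positive infimum. By (M2) they are at least $\delta$. So there are $t_0$ and $L$ such that
$$u\ge\delta/2\qquad\text{for }t\ge t_0\text{ and }y:=x-m(t)+L\le0 .$$

**A weighted estimate.** Let $f=u-P$, $w=\log(u/P)$ and $H=P(e^w-1-w)$. The computation (20) gives
$$H_t=H_{xx}-(P''/P)H-Pw_x^2-f\,K*f .$$
For $y\le0$ we have $H\asymp f^2$. Since $f_x=uw_x+fP'/P$, we also have $Pw_x^2\ge\lambda f_x^2-C\|P'\|_\infty^2f^2$. All these constants depend only on $\sigma$.

Take $\chi=e^{-2\mu y}$ and a smooth cutoff $\zeta(y)\in[0,1]$ equal to $1$ for $y\le-1$ and to $0$ for $y\ge0$. Let $E=\int\zeta\chi H$. This is finite. Indeed $f(0,\cdot)$ vanishes on $x<0$ and $K$ has all exponential moments, so $f$ and $f_x$ decay faster than any exponential at $-\infty$, locally uniformly in $t>0$.

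The functions $f$ and $f_x$ are bounded for $t\ge t_0$, and $\chi$ is integrable over $y\ge-1$. So the cutoff produces only bounded errors, and
$$E'\le-\int\chi\big(\lambda f_x^2+f\,g*f\big)+\varepsilon\int\chi|f|\,\big(j(\cdot-\ell)*|f|\big)+C\big(\mu+\|P'\|_{C^1}\big)\int\chi f^2+C_1 .$$
Here $C$ depends only on $\sigma$, while $C_1$ may depend on all the parameters.

By Lemma 8, for small $\mu$ the first term is at most $-c_0\int\chi f^2$, with $c_0=c_0(\sigma)>0$. Since $\sqrt{\chi(x)/\chi(x-z)}=e^{-\mu z}$, the second term is at most $\varepsilon e^{-\mu\ell+\mu^2/2}\int\chi f^2$.

Choose $\mu$ small, then $P$ close to a constant, and finally $\ell$ large. We obtain $E'\le-cE+C_1$, so $\int_{y\le-1}e^{-2\mu y}f^2$ is bounded in time. Since $f$ is bounded and uniformly Lipschitz, $|f|\le Ce^{2\mu y/3}$. This is the stated estimate.

Any limit $u_\infty$ as in the theorem satisfies $|u_\infty(t,x)-P(x+x_0)|\le Ce^{c(x-2t)}$ for some $x_0$. If it were a traveling wave, its speed would be $2$ by (2). Then $P(\xi+2t)-P(\xi)\to0$ as $\xi\to-\infty$ for every $t$, so $P$ would be constant. ∎

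*Remark.* The symmetrization of $K$ has the same steady state $P$. With the same datum, $u(t,x)-P(x)\to0$ as $x\to-\infty$ for each $t$. So the *uniform* convergence in Theorem 1 fails for some even kernels as well.

## 8. Proof of Theorem 4

We use $v$ and $V$ from Section 3, and write $D=D_A$ and $\gamma=2/(2+q)$. Since $v$ is bounded,
$$u(t,2t+x)\le Ce^{-x_+},\qquad V(t,x)\le C(1+x_+)^{-q}.\tag{26}$$

**Lemma 9.** *Every bounded entire solution with positive infimum equals $1$.*

*Proof.* Repeat Step 4 of Proposition 7 with the weight $\chi=\zeta^2=(1+x^2/R^2)^{-(1+q)/2}$, where $R$ is large. We have $|\zeta'|\le C\zeta/R$ and $|\chi''|\le C\chi/R^2$. Only the convolution error of Lemma 8 needs a new estimate. Since $\phi$ is even,
$$\Big|\int\zeta^2f\,\phi*f-\int\zeta f\,\phi*(\zeta f)\Big|\le\frac12\int f(x)^2\int(\zeta(x)-\zeta(z))^2\phi(x-z)\,dz\,dx .$$
For $|x-z|\le(R+|x|)/2$, the squared difference is at most $C\chi(x)\min(1,|x-z|/R)^2$. The remaining $z$ contribute at most
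$$CR^{-q}\chi(x)+C(R+|x|)^{-1-q}\int\chi\le CR^{-q}\chi(x).$$
The error is thus $o(1)\int\chi f^2$ as $R\to\infty$. Since $\hat\phi\ge0$, (23) follows, and the proof ends as before. ∎

### Two linear computations

Let $q<2$. For a nonnegative path $g$ on $[0,1]$, put $S_A(g)=\int_0^1(\dot g^2/4+Ag^{-q})\,d\tau$. Let $I=\int_0^1\sqrt{s^{-q}-1}\,ds$. Suppose $g$ has maximum $y$ and endpoint values at most $\varepsilon$. The inequality
$$\dot g^2/4+A(g^{-q}-y^{-q})\ge|\dot g|\sqrt{A(g^{-q}-y^{-q})}$$
gives
$$S_A(g)\ge Ay^{-q}+2\sqrt A\,Iy^{1-q/2}-C\varepsilon^{1-q/2}\ge\Theta_A-C\varepsilon^{1-q/2},\tag{27}$$
where $\Theta_A$ is the minimum over $y$ of the first two terms.

The Beta integral gives $\int_0^1(s^{-q}-1)^{-1/2}ds=J$, and integration by parts gives $I=qJ/(2-q)$. So the minimum is attained at $y^{1+q/2}=\sqrt A/J$, and $\Theta_At^{2\gamma-1}=D_A(t)$.

For this $y$, the solution of $\dot g^2/4=A(g^{-q}-y^{-q})$ goes from $0$ to $y$ and back in time $Jy^{1+q/2}/\sqrt A=1$. Call it $g_A$. It satisfies $S_A(g_A)=\Theta_A$ and $g_A(\tau)\asymp\min(\tau,1-\tau)^\gamma$.

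For $q=2$, the Dirichlet heat kernel of $\partial_y^2-Ay^{-2}$ on $(0,\infty)$ is the Bessel kernel
$$k_A(t,y,z)=\frac{\sqrt{yz}}{2t}\,I_\mu\!\Big(\frac{yz}{2t}\Big)e^{-(y^2+z^2)/4t},\qquad\mu=\sqrt{A+1/4}.$$
Hence
$$k_A(t,y,z)\le C(yz)^{\mu+1/2}e^{-D_A(t)},\tag{28}$$
with a matching lower bound when $y,z=O(\sqrt t)$.

### The lower bound

**Lemma 10.** *Suppose that, for some $A'$ and $K$, we have $V(s,x)\le A'x^{-q}$ whenever $s\ge K$ and $x\ge KD(s)$. Then for every $\varepsilon>0$, $u\to1$ uniformly on $x\le2t-(1+\varepsilon)D_{A'}(t)$.*

*Proof.* We first show that
$$\log v(t,1)\ge-(1+o(1))D_{A'}(t).\tag{29}$$

Let $q<2$. By the Feynman–Kac formula,
$$v(t,1)=\int v_0(y)G_t(1-y)\,\mathbb E\,e^{-\int_0^tV(s,X_s)ds}\,dy,$$
where $X$ is a Brownian bridge from $y$ to $1$ with variance parameter $2$. Restrict $y$ to a bounded set on which $v_0$ has positive mass. Shift the bridge by $F_s=t^\gamma g_{A'}(s/t)$. The Cameron–Martin formula and Jensen's inequality give
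$$\log\mathbb E\,e^{-\int V}\ge-\frac14\int_0^t\dot F_s^2\,ds-\int_0^t\mathbb E\,V(s,F_s+X_s)\,ds .$$
For fixed $\eta\in(0,1)$,
$$\mathbb P(X_s<-\eta F_s)\le C\exp\big(-c\min(s,t-s)^{2\gamma-1}\big).$$
Since $\gamma>1/2$, this event contributes $O(1)$ to the last integral. On its complement, substitute $s=t\tau$. For each $\tau\in(0,1)$ the hypothesis applies at large $t$, since $D(t)=o(t^\gamma)$. The bound (26) supplies the integrable majorant $Cg_{A'}^{-q}$. Letting $t\to\infty$ and then $\eta\to0$ gives (29).

Let $q=2$, and put $L=\log^2t$. Start from $v(1,\cdot)\ge c$ on $[1,2]$ and apply the lower bound for the Bessel kernel three times:

1. From time $1$ to $L^2$, use $V\le Cx^{-2}$ on $x>0$ to reach $[2L,3L]$.
2. From time $L^2$ to $t-L^2$, use $V\le A'(x-L)^{-2}$ on $x>L$ to return to $[2L,3L]$.
3. From time $t-L^2$ to $t$, use $V\le Cx^{-2}$ to reach $x=1$.

This gives $v(t,1)\ge L^{-C}e^{-D_{A'}(t)}$, which implies (29).

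We now pass from (29) to the front. Choose $c<2$ close to $2$, then $\eta$ small and $R$ large, so that
$$\lambda:=1-\eta-\frac{c^2}4-\frac{\pi^2}{4R^2}>0,\qquad\frac{2-c}\lambda\le1+\varepsilon .$$
For large $t$, put $\tau=(1+\varepsilon)D_{A'}(t)/\lambda$ and $t_0=t-\tau$. On the region $t_0\le s\le t$, $|y|\le R$, where $y=x-2t_0-c(s-t_0)$, define
$$\underline u(s,x)=\delta(\eta)\,e^{-\lambda(t-s)}e^{-c(y+R)/2}\cos\frac{\pi y}{2R}.$$
It solves $\underline u_s=\underline u_{xx}+(1-\eta)\underline u$ and is at most $\delta(\eta)$. By (29) at time $t_0-1$ and the parabolic Harnack inequality, $\underline u\le u$ at time $t_0$. By (5), this ordering persists. Hence
$$u\big(t,2t-(2-c)\tau\big)\ge\delta(\eta)e^{-R}.$$
By (M1), $u$ is bounded below on $x\le2t-(1+\varepsilon)^2D_{A'}(t)$. By Lemma 9 and compactness, $u\to1$ uniformly on $x\le2t-(1+\varepsilon)^3D_{A'}(t)$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

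By (26), Lemma 10 applies with some large $A'$. So for some $C_0$,
$$u(s,2s+z)\to1\quad\text{uniformly on }z\le-C_0D(s).\tag{30}$$
Split $V(s,x)=\int\phi(x-z)u(s,2s+z)\,dz$ at $z=-C_0D(s)$ and $z=x/2$. By (26) and (30), as $s,x\to\infty$,
$$V(s,x)\le(A+o(1))x^{-q}+CD(s)x^{-1-q}+Ce^{-x/2}.$$
Thus Lemma 10 applies with every $A'>A$. This proves the first assertion of Theorem 4.

### The upper bound

Fix $A'<A$. By (30) there is $T$ such that, for large $t$ and any $L\ge C_0D(t)$,
$$V(s,x)\ge A'(x_++L)^{-q}\qquad(T\le s\le t,\ x\in\mathbb R).$$

Let $q<2$ and take $L=\eta t^\gamma$. Let $X$ now be Brownian motion from $0$ with variance parameter $2$. For $|x|\le D(t)$, the Feynman–Kac formula gives
$$v(t,x)\le C\,\mathbb E\Big[\mathbf 1_{X_t\le2L}\exp\Big(-\int_0^tA'\big((X_s)_++2L\big)^{-q}ds\Big)\Big].$$
By Schilder's theorem, $t^{-\gamma}X_{t\,\cdot}$ satisfies a large deviation principle with speed $t^{2\gamma-1}$ and rate $\int\dot g^2/4$. Apply Varadhan's upper bound [7, §§4.3, 5.2], and then (27) to the path $g_++2\eta$. This gives
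$$\limsup_{t\to\infty}\ t^{1-2\gamma}\log\sup_{|x|\le D(t)}v(t,x)\le-\Theta_{A'}+C\eta^{1-q/2}.$$

Let $q=2$ and take $L=\log^2t$. On $x>-L$ we have $V\ge A'(x+2L)^{-2}$. So, by comparison and (28), for $|x|\le D(t)$,
$$v(t,x)\le Me^{-L}+\int_{-L}^\infty k_{A'}(t-T,x+2L,z+2L)\,v(T,z)\,dz\le L^Ce^{-D_{A'}(t)} .$$

In both cases, letting $\eta\to0$ and $A'\uparrow A$ gives $v(t,x)\le e^{-(1-o(1))D(t)}$ for $|x|\le D(t)$. Therefore $u(t,2t+x)=e^{-x}v(t,x)\to0$ uniformly for $-(1-\varepsilon)D(t)\le x\le D(t)$. For $x\ge D(t)$, use (26). ∎
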